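\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}

\title[Random Walk on Long Range Percolation Clusters]{Simple Random Walk on Long Range Percolation Clusters: Scaling Limits at and above the Critical Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We find the quenched scaling limit of simple random walk on long range percolation in $\Z^d$, $d\ge2$, with connection probabilities $\sim\beta|x-y|^{-s}$, for all exponents $s\ge d+2$. These are the exponents left by the stable limit theorems of Crawford--Sly and Berger--Tokushige. For $s>d+2$ the walk on any supercritical cluster converges to Brownian motion. For $s=d+2$, with nearest neighbor edges present, the limit is Brownian under the scaling $\sqrt{n\log n}$ if $d\ge3$, and under the scaling $\sqrt{n(\log n)^\gamma}$, $\gamma=\pi^2\beta/(\pi^2\beta+2)$, if $d=2$. The first result follows from a general one: the Kipnis--Varadhan theorem for reversible Markov chains holds from almost every starting point.
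\end{abstract}
\maketitle

\section{Introduction}
For reversible walks in random media, limit theorems averaged over the environment are much easier than quenched ones. The former follow in great generality from the work of Kipnis and Varadhan \cite{KV} and De Masi et al.\ \cite{DFGW}. For nearest neighbor percolation the latter came some twenty years later \cite{SS,BB,MP}, and relied on heat kernel estimates.

This paper concerns long range percolation (LRP). Each pair $\{x,y\}\subset\Z^d$ is an open edge, independently, with probability $p_{y-x}=\mathtt P(|y-x|)$, where
\[
\mathtt P(r)\sim\beta r^{-s},\qquad \beta>0,\ s>d.
\]
We call the model \emph{supercritical} if the probabilities $(1-\eps)p_z$ still produce an infinite cluster for some $\eps>0$. Let $\mu$ be the law of the configuration $\om$, let $\mu_0$ be this law conditioned on the origin being in the infinite cluster, and let $X_n$ be simple random walk on $\om$ started at $0$.

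Following a conjecture of Berger and Biskup \cite{BB}, Crawford and Sly \cite{CS} proved quenched convergence to an $(s-d)$-stable process for $s\in(d,d+1)$. Berger and Tokushige \cite{BT} extended this to $s\in[d+1,d+2)$ when $d\ge2$. For larger $s$, Biskup, Chen, Kumagai and Wang \cite{BCKW} obtained a Brownian limit when $s>2d$ and all nearest neighbor edges are open. They also showed that for $d+2<s<2d$ the corrector is not sublinear everywhere, which blocks the usual proof. Mitsche and Scali \cite{MS} recently proved diffusive mixing for $s>d+2$. At $s=d+2$, homogenization has been proved for a different model, in which every pair is joined by a conductance comparable to $|x-y|^{-d-2}$ \cite{BD,CGW}. We know of no scaling limit for LRP at this exponent.

Our first result covers the whole diffusive regime. Below $B$ is standard Brownian motion in $\R^d$, and convergence is in $D[0,1]$, hence uniform as the limit is continuous.

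\begin{maintheorem}\label{T1}
Let $d\ge2$ and $s>d+2$, and let the model be supercritical. There is $K>0$ such that for $\mu_0$-a.e.\ $\om$ the process $n^{-1/2}X_{\lfloor nt\rfloor}$ converges in law to $KB(t)$.
\end{maintheorem}

At the critical exponent the scaling depends on the dimension, and in the plane it also depends on $\beta$. Let $\bar d=\sum_zp_z$.

\begin{maintheorem}\label{T2}
Let $s=d+2$ and $\mathtt P(1)=1$. The following hold for $\mu$-a.e.\ $\om$.
\begin{enumerate}
\item[(i)] If $d\ge3$, then $(n\log n)^{-1/2}X_{\lfloor nt\rfloor}$ converges in law to $KB(t)$, where
\[
K^2=\frac{\beta V_d}{2\bar d}\,\E\Big[\frac1{1+R+R'}\Big].
\]
Here $V_d$ is the volume of the unit ball, and $R,R'$ are independent copies of the effective resistance from $0$ to infinity.
\item[(ii)] If $d=2$ and $\mathtt P(r)=\beta r^{-4}+O(r^{-4-\eta})$ for some $\eta>0$, then there is a constant $K>0$ such that $(n(\log n)^\gamma)^{-1/2}X_{\lfloor nt\rfloor}$ converges in law to $KB(t)$, where
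\[
\gamma=\frac{\pi^2\beta}{\pi^2\beta+2}.
\]
\end{enumerate}
\end{maintheorem}

Together with \cite{CS,BT}, these theorems give the scaling limit for every $d\ge2$ and $s>d$. We have not removed the assumption $\mathtt P(1)=1$ at $s=d+2$. We also say nothing about $d=1$, $s=2$, for which see \cite{FHK}.

The convergence in Theorem \ref{T1} needs no information on the geometry of the cluster. It comes from the following statement.

\begin{maintheorem}\label{T3}
Let $(\xi_j)$ be a Markov chain with kernel $P$, reversible and ergodic with respect to a probability measure $\pi$. Let $F(x,y)=-F(y,x)$ satisfy $E_\pi F(\xi_0,\xi_1)^2<\infty$. Then there is an antisymmetric square integrable $H$, with $\int H(x,y)P(x,dy)=0$, such that for $\pi$-a.e.\ $x$,
\[
n^{-1/2}\max_{j\le n}\Big|\sum_{i<j}(F-H)(\xi_i,\xi_{i+1})\Big|\to0\quad\text{in $P_x$-probability}.
\]
Consequently the invariance principle holds under $P_x$, for $\pi$-a.e.\ $x$, for the sums $\sum F(\xi_i,\xi_{i+1})$. The same is true of $\sum f(\xi_i)$ for every $f\in(I-P)^{1/2}L^2(\pi)$.
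\end{maintheorem}

The last assertion answers a question going back to \cite{KV}. It was known under stronger spectral conditions \cite{DL,CP}. Theorem \ref{T3} also gives the quenched invariance principle for ergodic conductances under first moment conditions (Corollary \ref{C:rcm}). Higher moments were needed in \cite{BS,BCKW}, and moments of order less than one do not suffice \cite{BBT}.

The paper is arranged as follows. Section \ref{S:not} fixes notation and Section \ref{S:out} describes the proofs. Section \ref{S:apr} collects the estimates needed at $s=d+2$. Sections \ref{S:rev} and \ref{S:T1}, which do not use them, prove Theorems \ref{T3} and \ref{T1}. The two parts of Theorem \ref{T2} are proved in Sections \ref{S:high} and \ref{S:two}. The planar estimates are proved in Section \ref{S:tech}.

\section{Notations, Basic Objects}\label{S:not}
We write $\E$ for expectation under $\mu$, and $P^\om,E^\om$ for the quenched law and expectation. Let $\nu=\deg(0)\mu/\bar d$, and let $\nu_0$ be $\nu$ conditioned on $0$ being in the infinite cluster. The environment seen from the walk is reversible under $\nu$, and ergodic under $\nu_0$ \cite{DFGW,CS}. The annealed law is $\mathbb P_\nu$. Let $B_r(x)$ be the $\ell^\infty$ ball, $B_r=B_r(0)$, and let $u_Q$ be the average of $u$ over a box $Q$. A quantity is \emph{negligible} in a large parameter $k$ if it is $O(k^{-A})$ for every $A$.

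A \emph{flow} is an antisymmetric function $F_{xy}$ on open edges. Put
\[
\dv F(x)=\sum_yF_{xy},\qquad \Gamma F(x)=\sum_y|F_{xy}|^2,\qquad \cE(F)=\tfrac12\sum_x\Gamma F(x).
\]
For a function $u$ let $\nabla u_{xy}=\om_{xy}(u(y)-u(x))$ and $\cE(u)=\cE(\nabla u)$. In $\cE(u;Q)$ only edges inside $Q$ are counted, and in $\cE_1(u;Q)$ only nearest neighbor ones. For an oriented pair $e=(x,y)$, $\mathbf1_e$ is the unit flow along $e$.

A \emph{field} is a flow that depends on $\om$ in a translation covariant way. Fields with $\|F\|^2=\frac12\E\,\Gamma F(0)<\infty$ form a Hilbert space. A function $v$ of $\om$ is identified with the stationary function $v(x)=v(\tau_x\om)$, where $\tau_x$ is the shift. Then $\langle F,\nabla v\rangle=-\E[v\dv F(0)]$ for bounded $v$. The displacement field is $Z_{xy}=\om_{xy}(y-x)$. Its restrictions by edge length are $Z^{\le r}$ and $Z^{>r}$. Set
\[
S_j(F)=\sum_{i<j}F_{X_iX_{i+1}},\qquad \langle F\rangle_j=\sum_{i<j}\frac{\Gamma F(X_i)}{\deg X_i},\qquad DF=\frac{\dv F}{\deg}.
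\]
Thus $X_j=S_j(Z)$. We use the forward--backward decomposition of Lyons and Zheng \cite{LZ}:
\begin{equation}\label{LZ}
2S_j(F)=\sum_{i<j}(d_i-\hat d_i)+DF(X_0)-DF(X_j).
\end{equation}
Here $d_i=F_{X_iX_{i+1}}-DF(X_i)$ are martingale differences. Under $\mathbb P_\nu$, the $\hat d_i=F_{X_{i+1}X_i}-DF(X_{i+1})$ are martingale differences in reversed time.

By ``Borel--Cantelli'' we also mean that if $Y_k\ge0$ and $\sum_k\E_\nu Y_k<\infty$, then $E^\om Y_k\to0$ for $\nu$-a.e.\ $\om$. Our normalizations are regularly varying of index $1/2$, so by Brownian scaling it suffices to prove the theorems along $n=2^k$. \emph{From now on $n=2^k$.}

\section{Outline of the Proof}\label{S:out}
For Theorem \ref{T3} we write $F=\nabla v_k+W_k$, where $v_k$ solves the resolvent equation at time scale $n$. An estimate on capacities shows that $v_k$ is small along the path, with probabilities summable in $k$. The argument is modelled on the capacitary strong type inequality of Maz'ya and Hansson \cite{Ha}. The difficulty is that $W_k$ changes with $k$, so the ergodic theorem does not control its quadratic variation. We show that $\nabla v_k$ and $W_k$ are nearly orthogonal along almost every path, a pathwise form of the div--curl lemma. Hence the quadratic variation of $W_k$ is asymptotically bounded by that of the fixed function $F$.

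When $s=d+2$, each scale of edge lengths contributes equally to $\|Z\|^2$. A long edge $\{x,y\}$ is in series with the resistances $R_x,R_y$ around its endpoints, so it acts as a conductance $(1+R_x+R_y)^{-1}$. The same local mechanism underlies the coupling in \cite{CS}. For $d\ge3$ these resistances are bounded, and an explicit local corrector suffices.

For $d=2$ they grow with the scale. Let $\sigma(t)$ be the conductivity of the graph of edges of length at most $e^t$, and $\cR(t)$ the resistance from a point to distance $e^t$. One expects
\[
\sigma'\approx\frac{\pi\beta}{4\cR},\qquad \cR'\approx\frac1{2\pi\sigma},
\]
which gives $\sigma\asymp t^\gamma$ and $\cR\asymp t^{1-\gamma}$. We prove one direction with test functions and the other with flows. The flows require the graph of range $e^t$ to homogenize by scale $e^{t+t^{2/3}}$. For this we combine the variance method of Gloria and Otto \cite{GO} with hole filling, keeping the square root dependence on the ellipticity ratio as in \cite{PS}. Scale by scale arguments of a similar spirit appear, for divergence free drifts, in \cite{CMOW,ABK}.

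\section{A priori Estimates}\label{S:apr}
In this section $\mathtt P(1)=1$, so that $\mu\le\bar d\,\nu$. Let $b_n^2=n(\log n)^a$ with $a\in(0,1]$. Let $\lambda_n=\log n$ if $d=2$ and $\lambda_n=1$ otherwise. For $g\in L^2(\mu)$ put
\[
N(g)^2=\sum_x|\mathrm{Cov}(g(0),g(x))|.
\]

\begin{lemma}[Variances of Additive Functionals]\label{L:var}
Every field satisfies $\E_\nu\max_{j\le n}|S_j(F)|^2\le Cn\|F\|^2$. Every $g\in L^2(\mu)$ satisfies
\[
\E_\nu\max_{j\le n}\Big|\sum_{i<j}\frac{g(X_i)}{\deg X_i}-\frac{j\,\E g}{\bar d}\Big|^2\le Cn\lambda_n\big(N(g)^2+(\E g)^2\big).
\]
If $d\ge3$ and $\E g=0$, then $g=\dv\Theta$ for a field with $\|\Theta\|\le CN(g)$.
\end{lemma}
\begin{proof}
The first bound follows from \eqref{LZ} and Doob's inequality. Suppose $\E g=0$. Let $u$ be the convolution of $g$ with the Green function of $n^{-1}-\Delta$ on the nearest neighbor lattice, which is at most $C\lambda_n$. Let $\Theta=-\nabla u$ on nearest neighbor edges and $\Theta=0$ elsewhere. Then
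\[
g=u/n+\dv\Theta,\qquad \|\Theta\|^2+\E u^2/n=\E[ug]\le C\lambda_nN(g)^2.
\]
The sum $\sum_{i<j}D\Theta(X_i)$ is $S_j(\Theta)$ minus a martingale, so the first bound and Doob's inequality control it. The term $u/n$ is bounded by Cauchy--Schwarz. For general $g$, apply this to $g-\E g$ and to $\deg-\bar d$. For the last claim let $n\to\infty$ and take a weak limit of $\Theta$.
\end{proof}

\begin{lemma}[Fields of Small Variation Don't Matter]\label{L:small}
Let $F^k$ be fields with $\|F^k\|\le k^C$, and let $\tau_k\le n$ be stopping times. Suppose that for some $c>0$, a.s., $E^\om\langle F^k\rangle_{\tau_k}\le b_n^2k^{-c}$ for all large $k$. Then a.s.\ $\max_{j\le\tau_k}|S_j(F^k)|/b_n\to0$ in $P^\om$-probability.
\end{lemma}
\begin{proof}
For a martingale $M$, let $V$ be the sum of its quadratic variation and its predictable quadratic variation. Then $\exp(\theta M-\theta^2V/2)$ is a supermartingale for each real $\theta$ \cite{BTo}. Restart it at the first times at which $V$ reaches $0,\eps,\dots,m\eps$. This gives
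\[
P\big(\exists\,i<j\le n:\ V_j-V_i\le\eps,\ |M_j-M_i|>2x\big)\le \frac{EV_n}{m\eps}+2(m+1)e^{-x^2/4\eps}.
\]
Apply this under $\mathbb P_\nu$ to both martingales in \eqref{LZ}, with $\eps=b_n^2k^{-c/2}$, $x=b_nk^{-c/8}$ and $m$ a large power of $k$. The bound is summable in $k$. So a.s.\ both exceptional events have $P^\om$-probability tending to $0$.

By hypothesis, with $P^\om$-probability tending to one,
\[
\langle F^k\rangle_{\tau_k}+\sum_{i<\tau_k}|F^k_{X_iX_{i+1}}|^2\le\eps/3.
\]
On this event $V$ increases by at most $\eps$, for either martingale, on the interval $[0,\tau_k-1]$. The drift terms in \eqref{LZ} for $j<\tau_k$, and the last step, are at most $\sqrt\eps$.
\end{proof}

\begin{lemma}[The Martingale Part]\label{L:mart}
Let $H^k,W^k$ be $\R^d$-valued fields with $\dv H^k=0$, and let $r_k=o(b_n)$. Suppose that $\|H^k-W^k\|$ and $\|(|W^k|-r_k)_+\|$ are negligible. Suppose that for each unit vector $\e$ there are $g_k$ such that $\E|g_k-\Gamma(\e\cdot W^k)|$ is negligible and
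\[
\frac{\E g_k}{\bar d(\log n)^a}\to K^2,\qquad \sum_k\frac{\lambda_nN(g_k)^2}{nk^{2a}}<\infty.
\]
Then for a.e.\ $\om$, $S_{\lfloor nt\rfloor}(H^k)/b_n$ converges in law to $KB(t)$.
\end{lemma}
\begin{proof}
By Lemma \ref{L:var} and Borel--Cantelli, a.s.\ $\langle\e\cdot W^k\rangle_{\lfloor nt\rfloor}/b_n^2\to K^2t$ and $\langle H^k-W^k\rangle_n/b_n^2\to0$ in $P^\om$-probability. Finitely many $\e$ determine the bracket of the martingale $S(H^k)$. On an edge where $|H^k|>\delta b_n\ge2r_k$ we have $|H^k|\le2|H^k-W^k|+2(|W^k|-r_k)_+$. This gives Lindeberg's condition, and the martingale invariance principle applies.
\end{proof}

\subsection{Estimates in the plane}
Assume the hypotheses of Theorem \ref{T2}(ii). In the planar arguments $t$ denotes the logarithm of a length. Let $\om^t$ be the graph of open edges of length at most $e^t$. Let $Z^t$ and $\nabla^tv$ be the restrictions of $Z$ and $\nabla v$ to it. Define
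\[
\sigma(t)=\inf_{v\text{ bounded}}\|Z_1^t+\nabla^tv\|^2.
\]
Then $\sigma$ is nondecreasing and $\sigma\ge1$. Let $H^t$ be the projection of $Z^t$ orthogonally to the gradients $\nabla^tv$. It is a function of $\om^t$, it is divergence free, and by lattice symmetry $\langle H_i^t,H_j^t\rangle=\sigma(t)\delta_{ij}$. The next three statements are proved in Section \ref{S:tech}.

\begin{proposition}[Growth of the Conductivity]\label{P:sigma}
There is $\sigma_*\in(0,\infty)$ such that $\sigma(t)\sim\sigma_*t^\gamma$.
\end{proposition}

\begin{proposition}[Poincar\'e Inequality with the Effective Constant]\label{P:poin}
Let $Q,Q'$ be adjacent boxes of side $\rho$. Outside an event of probability $Ce^{-\sqrt\rho}$, every $u$ satisfies
\[
(u_Q-u_{Q'})^2\le C(\log\rho)^{-\gamma}\cE(u;5Q),
\]
where only edges of length at most $\rho$ are counted.
\end{proposition}

\begin{proposition}[Bounded Local Correctors]\label{P:loc}
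Let $t'=t+t^{2/3}$ and $\ell=e^{t'}$. There are $\R^2$-valued $v^0,v$, bounded by $2\ell$, such that $W^0=Z^t+\nabla^tv^0$ and $W=Z^{t'}+\nabla^{t'}v$ have the following properties. The norm $\|W^0-H^t\|$ is negligible in $t$, and $\|W-H^t\|^2\le Ct^{\gamma-1/6}$. For unit vectors $\e$, both $N(\Gamma(\e\cdot W^0))$ and $N(\Gamma(W-W^0))$ are at most $C\ell t^5$.
\end{proposition}

\section{Reversible Chains Started at a Point}\label{S:rev}
We work in the setting of Theorem \ref{T3}. In this section $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to the law of $(\xi_0,\xi_1)$ under $P_\pi$, and $(\cdot,\cdot)$ refers to $L^2(\pi)$. Write $\nabla u(x,y)=u(y)-u(x)$, $DF(x)=\int F(x,y)P(x,dy)$ and $S_j(F)=\sum_{i<j}F(\xi_i,\xi_{i+1})$. Reversibility gives $\langle F,\nabla u\rangle=-2(DF,u)$. Define
\[
v_k=-(n^{-1}+I-P)^{-1}DF,\qquad W_k=F-\nabla v_k,\qquad\text{so that}\quad DW_k=-v_k/n,
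\]
and
\[
U_k=n^{-1/2}\max\Big\{\max_{j\le n}|v_k(\xi_j)|,\ \max_{j<n}|F(\xi_j,\xi_{j+1})|\Big\}.
\]
Let $\varphi(x)=x^4$ on $[0,1]$ and $\varphi(x)=4x-3$ for $x\ge1$. This function is convex, and $\varphi(2x)\le16\varphi(x)$.

\begin{lemma}[The Corrector is Small along the Path]\label{L:cap}
We have $\sum_kE_\pi\varphi(U_k)\le C\|F\|^2$.
\end{lemma}
\begin{proof}
Since $\int_0^\infty\varphi'(\lambda)\lambda^{-2}d\lambda<\infty$, it is enough to show that $\sum_kP_\pi(U_k>\lambda)\le C\|F\|^2/\lambda^2$. By homogeneity take $\lambda=1$. The maximum over $F$ contributes at most $\sum_k2^kP_\pi(F^2>2^k)\le2\|F\|^2$. Replacing $F$ by $-F$, it remains to consider the first time $T_k\ge0$ at which the chain is in $A_k=\{v_k>2^{k/2}\}$.

Let
\[
h_k(x)=E_x(1+2^{-k})^{-T_k},\qquad m_k=(2^{-k}+I-P)h_k,\qquad c_k=\int m_k\,d\pi.
\]
Then $0\le h_k\le1$, and $m_k$ is nonnegative and vanishes off $A_k$. Also $P_\pi(T_k\le2^k)\le e\int h_kd\pi=e2^kc_k$. We have
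\[
2^{k/2}c_k\le(v_k,m_k)=-(DF,h_k)=\tfrac12\langle F,\nabla h_k\rangle,
\]
\[
\langle\nabla h_k,\nabla h_l\rangle=2(h_k,(I-P)h_l)\le2(h_k,m_l)\le2c_l.
\]
Fix $k_0$, and put $\Sigma=\sum_{k\le k_0}2^kc_k$ and $h=\sum_{k\le k_0}2^{k/2}h_k$. The second display gives
\[
\|\nabla h\|^2\le4\sum_{k\le l\le k_0}2^{(k+l)/2}c_l\le14\Sigma.
\]
The first gives $\Sigma\le\frac12\|F\|\|\nabla h\|$. Hence $\Sigma\le4\|F\|^2$ for every $k_0$.
\end{proof}

Write $w_j=W_k(\xi_j,\xi_{j+1})$, $Q_k=n^{-1}\sum_{j<n}w_j^2$ and $\bar Q_k=n^{-1}\sum_{j<n}F(\xi_j,\xi_{j+1})^2$. Note that for $j<n$,
\begin{equation}\label{jumps}
|w_j|\le3\sqrt n\,U_k,\qquad |DW_k(\xi_j)|\le U_k/\sqrt n.
\end{equation}

\begin{lemma}[Quadratic Variation of the Corrected Sum]\label{L:qv}
$P_\pi$-a.s., $\limsup_kQ_k\le2\|F\|^2$.
\end{lemma}
\begin{proof}
Let
\[
Y^+=\frac1n\sum_{j<n}v_k(\xi_j)W_k(\xi_j,\xi_{j+1}),\qquad Y^-=\frac1n\sum_{j<n}v_k(\xi_{j+1})W_k(\xi_{j+1},\xi_j).
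\]
By antisymmetry, $Y^++Y^-=-n^{-1}\sum_jw_j\nabla v_k(\xi_j,\xi_{j+1})$. Since $W_k^2=W_kF-W_k\nabla v_k$ and $W_kF\le(W_k^2+F^2)/2$, we get
\[
Q_k\le\bar Q_k+2|Y^++Y^-|.
\]
Time reversal exchanges $Y^+$ and $Y^-$ and fixes $Q_k$. Therefore
\[
P_\pi(1<Q_k\le2,\ \bar Q_k\le\tfrac12)\le2P_\pi(|Y^+|\ge\tfrac18,\ Q_k\le2).
\]
Consider the martingale $N_j=n^{-1}\sum_{i<j}v_k(\xi_i)(w_i-DW_k(\xi_i))$. By \eqref{jumps}, $|Y^+-N_n|\le U_k^2$. Let $T$ be the minimum of $n$ and the first $j$ with $|v_k(\xi_j)|>\sqrt n/4$ or $\sum_{i<j}w_i^2>2n$. On the event $\{|Y^+|\ge\frac18,\ Q_k\le2,\ U_k\le\frac14\}$ we have $T=n$ and $|N_T|\ge\frac1{16}$. On the other hand, by \eqref{jumps} the quadratic variation always satisfies
\[
[N]_T^{1/2}\le C(U_k\wedge1)(1+U_k)\le2CU_k.
\]
The inequality of Burkholder, Davis and Gundy for convex functions of moderate growth \cite{BDG} states that $E\varphi(|N_T|)\le CE\varphi([N]_T^{1/2})$. Thus
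\[
P_\pi(1<Q_k\le2,\ \bar Q_k\le\tfrac12)\le2P_\pi(U_k>\tfrac14)+CE_\pi\varphi(U_k)\le CE_\pi\varphi(U_k).
\]
By Lemma \ref{L:cap} the sum over $k$ is at most $C\|F\|^2$. Apply this to $F/\sqrt{2^i\lambda}$ and sum over $i\ge0$:
\[
\sum_kP_\pi(Q_k>\lambda,\ \bar Q_k\le\lambda/2)\le C\|F\|^2/\lambda.
\]
Birkhoff's theorem gives $\bar Q_k\to\|F\|^2$ a.s. The claim follows by applying Borel--Cantelli with $\lambda>2\|F\|^2$.
\end{proof}

\begin{proposition}\label{P:max}
For $\pi$-a.e.\ $x$ and all $\delta>0$,
\[
\limsup_kP_x\Big(\max_{j\le n}|S_j(F)|>\delta\sqrt n\Big)\le C\|F\|/\delta.
\]
\end{proposition}
\begin{proof}
We may assume $\|F\|>0$. By Lemma \ref{L:cap} and Jensen's inequality, $E_xU_k\to0$ for a.e.\ $x$. The martingale $M_j=\sum_{i<j}(w_i-DW_k(\xi_i))$ satisfies $|S_j(F)-M_j|\le3\sqrt n\,U_k$ for $j\le n$. Let $T$ be the minimum of $n$ and the first $j$ with $\sum_{i<j}w_i^2>3n\|F\|^2$. By Lemma \ref{L:qv}, $P_x(T<n)\to0$ for a.e.\ $x$. By Davis' inequality and \eqref{jumps},
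\[
E_x\max_{j\le T}|M_j|\le C\sqrt n\,(\|F\|+E_xU_k).
\]
Now use Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $H$ be the projection of $F$ orthogonally to the gradients of bounded functions. Then $DH=0$. Choose bounded $u_m$ with $\|F-H-\nabla u_m\|\to0$. Since $|S_j(\nabla u_m)|\le2\|u_m\|_\infty$, Proposition \ref{P:max} applied to each $F-H-\nabla u_m$ proves the first assertion. It passes from dyadic to all $n$ by monotonicity of the maximum.

The sum $S_j(H)$ is a martingale. Birkhoff's theorem gives the convergence of its bracket and Lindeberg's condition $P_\pi$-a.s., hence $P_x$-a.s.\ for a.e.\ $x$. So it satisfies the invariance principle under $P_x$, with variance $\|H\|^2$.

If $f\in(I-P)^{1/2}L^2$, then $|(f,u)|\le C\|\nabla u\|$. By the Riesz theorem $f=DF$ for an antisymmetric square integrable $F$. Then $\sum_{i<j}f(\xi_i)$ equals $S_j(F-H)$ plus the martingale with increments $H-F+DF$, to which the same argument applies.
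\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S:T1}
Almost surely $\om$ has no periods, so each step of the walk is an antisymmetric function of two consecutive environments. It is square integrable under $\nu_0$ since $s>d+2$. Apply Theorem \ref{T3} to each coordinate. The resulting vector martingale has a bracket which, by lattice symmetry, grows like $K^2nI$. This gives quenched convergence to $KB$, with $K^2$ a positive multiple of
\[
\inf_{v\text{ bounded}}\|Z_1+\nabla v\|^2.
\]
We have included the finite clusters in this norm. They do not affect the infimum, because on clusters of bounded diameter a bounded $v$ can make $x_1+v(x)$ constant. It remains to show that the infimum is positive.

We use two results on lattice symmetric irreducible kernels $J$, for which edges are open with probability $1-e^{-\beta'J}$, in dimension $d\ge2$ and for $\beta'>\beta_c(J)$.
\begin{itemize}
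\item If $J(z)\asymp|z|^{-s}$ for large $z$, with $s>d$, then some finite range truncation still percolates \cite[Theorem 1.8]{Be}, \cite[Theorem 1.3]{Ba}.
\item If $J$ has finite range, then the graph distance between $\hat0$ and $\widehat{Lx}$, divided by $L$, converges a.s.\ to a finite constant \cite[Theorem 1.1]{Ba}. Here $\hat y$ is the point of the infinite cluster closest to $y$.
\end{itemize}
The kernel $J=-\log(1-(1-\eps/2)p)$ has $\beta_c<1$. By the first result, $\om$ contains a strictly supercritical finite range percolation $\om'$, to which the second applies.

For $y\in L\Z^d$, let $y^*$ be the point of $B_{L/4}(y)$ closest to $y$ whose $\om'$-cluster leaves $B_{L/2}(y)$, with ties broken as for $\hat y$. Then $y^*=\hat y$ with probability tending to one. Call an edge $\{y,z\}$ of $L\Z^d$ good if $y^*,z^*$ exist and are joined in $\om'$ by a path of at most $C_1L$ steps. For suitable $C_1$ this has probability tending to one, and its range of dependence in units of $L$ is bounded.

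By \cite{LSS} we can fix $L$ so that good edges dominate Bernoulli percolation of parameter $3/4$. Apply \cite[Lemma 11.22]{Gr} in parallel planes. It shows that a cube of side $M$ in $L\Z^d$ has, in expectation, at least $cM^{d-1}$ edge disjoint good crossings in the first direction.

Let $v$ be bounded and $M$ large. Along the open path corresponding to a crossing, $x_1+v(x)$ increases by at least $ML/2$. Each open edge is used a bounded number of times in total. So the expected sum of $|Z_1+\nabla v|$ over the open edges of $B_{CM}$ is at least $cM^d$, with $c,C$ independent of $v$. Cauchy--Schwarz gives $\|Z_1+\nabla v\|\ge c'>0$. \qed

\begin{corollary}\label{C:rcm}
Let $(C_{xy})$ be stationary ergodic symmetric conductances on $\Z^d$. Suppose that $\E\sum_zC_{0z}|z|^2<\infty$, and that $\E C_{0z}^{-1}<\infty$ for $|z|=1$. Then the associated discrete time walk satisfies the quenched invariance principle, with nondegenerate covariance.
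\end{corollary}
\begin{proof}
Attach i.i.d.\ labels to the sites to rule out periods. The environment chain is reversible and ergodic \cite{DFGW}, so Theorem \ref{T3} applies. For $\Psi(x)=\e\cdot x+v(x)$ and $|z|=1$, Cauchy--Schwarz gives
\[
(\e\cdot z)^2\le\E C_{0z}^{-1}\cdot\E\, C_{0z}(\Psi(z)-\Psi(0))^2,
\]
which is nondegeneracy.
\end{proof}

\section{Proof of Theorem \ref{T2} for $d\ge3$}\label{S:high}
Take $a=1$ and
\[
m=\lceil e^{\sqrt k}\rceil,\qquad M=m^d,\qquad \ell=M^{10d},\qquad r=\sqrt n\,k^{1/4}.
\]
The \emph{base graph} consists of the open edges of length at most $M$, and $\nabla^0$ is its gradient. A pair is \emph{long} if its length is in $(\ell,r]$. Sums over $e=(x,y)$ run over long pairs, each with one orientation, and $z_e=y-x$. Over long $z$, the sums of $p_z|z|$, $p_z|z|^2$ and $p_z|z|^4$ are at most $C/\ell$, $Ck$ and $Cr^2$.

\subsection{The local corrector}
Let $G_x$ be the Green function of the base graph with pole $x$, killed outside $B_m(x)$. Let $R_x=G_x(x)\le C$. Then $-\dv\nabla^0G_x=\delta_x-h_x$, where $h_x$ is a probability measure on $B_{2M}(x)$.

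With probability $1-O(m^{-d})$, no edge longer than $M$ touches $B_m$. Hence $R_0$ converges in law to $R$.

Let $\bar G_x$ be the Green function without killing. The flow $\theta_x=-\nabla^0(\bar G_x-G_x)$ has divergence $h_x$ and energy $\bar G_x(x)-R_x$. To bound this energy, consider the walk that crosses each base edge at rate one. By Nash's inequality its heat kernel at time $u$ is at most $Cu^{-d/2}$. Its environment is stationary under $\mu$, so it leaves $B_m$ by time $T$ with annealed probability at most $CT/m$. Taking $T=m^{2/5}$ gives
\begin{equation}\label{theta}
\E\,\cE(\theta_0)\le CT^2/m+CT^{-1/2}\le Cm^{-1/5}.
\end{equation}

For a long pair let
\[
c_e=(1+R_x+R_y)^{-1},\qquad v_e=c_e(G_y-G_x),\qquad w_e=c_e\mathbf1_e-\nabla^0v_e.
\]
Then $|v_e|\le1$, $v_e(y)-v_e(x)=1-c_e$, $\cE(w_e)=c_e$ and $\dv w_e=c_e(h_x-h_y)$. Define
\[
v=\sum_e\om_ez_ev_e,\qquad W=\sum_e\om_ez_ew_e,\qquad F=Z^{\le r}-Z^{\le\ell}-\nabla v-W.
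\]

The field $F$ vanishes on base edges. On any other open edge $e'$, it equals $-\sum_{e\ne e'}\om_ez_e\nabla_{e'}v_e$. By independence,
\[
\|F\|^2\le CM^{-2}\,\E\Big(\sum_e\om_e|z_e||v_e(0)|\Big)^2\le CM^{-2}m^dk,
\]
which is negligible.

Let $\Xi$ be the sum of $\om_e\om_{e'}|z_e||z_{e'}|$ over distinct $e,e'$ that both have an endpoint in $B_{2M}$. Then $\E[\deg(0)\Xi]\le CM^{2d}\ell^{-2}$ is negligible. For $0\le a_i\le r$ one has $(\sum a_i-r)_+^2\le\sum_{i\ne j}a_ia_j$. Therefore $(|v(0)|-r)_+^2\le\Xi$, and $\|(|W|-r)_+\|$ is negligible. Moreover, $\Gamma(\e\cdot W)(0)$ differs by at most $\deg(0)\Xi$ from $g(0)$, where
\[
g=\sum_e\om_e(\e\cdot z_e)^2\,\Gamma w_e.
\]

\subsection{The martingale part}
Let $f_e$ be a translation covariant family of functions with $\sum_w|f_e(w)|\le2$. Suppose that $f_e$ is supported within $2M$ of the endpoints of $e$, and is determined by the base edges there. For deterministic $\alpha(z)$,
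\begin{equation}\label{cov}
\begin{aligned}
N\Big(\sum_ep_e\alpha(z_e)f_e\Big)^2&\le CM^d\Big(\sum_zp_z|\alpha(z)|\Big)^2,\\
N\Big(\sum_e\om_e\alpha(z_e)f_e\Big)^2&\le CM^d\Big(\sum_zp_z|\alpha(z)|\Big)^2+C\sum_zp_z\alpha(z)^2.
\end{aligned}
\end{equation}
Indeed, the terms $e,e'$ are independent unless they have endpoints within $4M$ of each other. In that case $\sum_w|\mathrm{Cov}(f_e(0),f_{e'}(w))|\le4\E|f_e(0)|$, and we sum over $e'$ and then over $e$. The last term comes from $e=e'$.

We have $\dv W=\dv\Theta_1+f$, where
\[
\Theta_1=\sum_e(\om_e-p_e)z_ec_e(\theta_x-\theta_y),\qquad f=\sum_ep_ez_ec_e(h_x-h_y).
\]
Given the base graph, the terms of $\Theta_1$ are independent and centered. So \eqref{theta} gives $\|\Theta_1\|^2\le Ckm^{-1/5}$. Next, $\E f=0$, and $N(f)^2\le CM^d\ell^{-2}$ by \eqref{cov}. By Lemma \ref{L:var}, $f=\dv\Theta_2$ with $\|\Theta_2\|$ negligible. Thus $H=W-\Theta_1-\Theta_2$ is divergence free and $\|H-W\|$ is negligible.

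By \eqref{cov}, $N(g)^2\le CM^dk^2+Cr^2\le Cnk^{1/2}$. Also
\[
\E g=\sum_{z\text{ long}}p_z(\e\cdot z)^2\,\E c_{(0,z)}\sim\tfrac12\beta V_d\,\E\Big[\frac1{1+R+R'}\Big]\log n.
\]
Lemma \ref{L:mart} shows that $S_{\lfloor nt\rfloor}(H)/b_n$ converges to $KB(t)$, with the stated $K$.

\subsection{The remaining terms}
We have
\[
X_j-S_j(H)=S_j(W-H+F)+v(X_j)-v(0)+S_j(Z^{\le\ell})+S_j(Z^{>r}).
\]
We show that each term is $o(b_n)$, uniformly in $j\le n$, in quenched probability.

For the first term use Lemma \ref{L:var} and Borel--Cantelli. For the terms in $v$, note that $r=o(b_n)$ and $\E_\nu\max_{j\le n}(|v(X_j)|-r)_+^2\le Cn\E[\deg(0)\Xi]$.

The function $\Gamma Z^{\le\ell}$ has mean at most $C\sqrt k$, and $N(\Gamma Z^{\le\ell})\le C\ell$. By Lemma \ref{L:var}, a.s.\ $E^\om\langle Z^{\le\ell}\rangle_n\le Cn\sqrt k$ for large $k$. So Lemma \ref{L:small} applies to this term.

Finally, let $q_x$ be the probability that the walk on the graph of edges of length at most $r$ visits $x$ by time $n$. The true walk agrees with this one until it meets a longer edge. The quenched probability of doing so by time $n$ is at most
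\[
Y=\sum_{\{x,y\}:\,|x-y|>r}\om_{xy}(q_x+q_y).
\]
Given the shorter edges, $Y$ has mean at most $Cn/r^2\to0$ and variance at most $Cr^{-2}\sum q_x^2$. The Green function $G$ of the truncated graph with pole $0$ has bounded energy, so $\sum G(x)^6\le C$ by Sobolev's inequality. With degrees taken in that graph, $q_x\le G(x)\deg x$ and $\E\sum q_x\deg x\le Cn$. Splitting according to whether $G(x)>n^{-1/7}$ gives $\E\sum q_x^2\le Cn^{6/7}$. The expected variances are therefore summable, and $Y\to0$ a.s. \qed

\section{Proof of Theorem \ref{T2} for $d=2$}\label{S:two}
Take $a=\gamma$ and $\ell=\sqrt n\,k^{-10}$. Define $t$ by $t'=t+t^{2/3}=\log\ell$, so that $t\sim\frac12\log n$. With the notation of Proposition \ref{P:loc},
\[
Z=H^t+(W^0-H^t)+(W-W^0)-\nabla v+F,
\]
where $F$ is supported on edges longer than $\ell$ and $|F_{xy}|\le5|x-y|$.

By Propositions \ref{P:sigma} and \ref{P:loc}, Lemma \ref{L:mart} applies to $H^t$ and $W^0$, with $K^2=2^{1-\gamma}\sigma_*/\bar d$. The term $W^0-H^t$ is handled by Lemma \ref{L:var}, and $|v|\le2\ell=o(b_n)$. By Lemma \ref{L:var} again, a.s.\ $E^\om\langle W-W^0\rangle_n\le Cnk^{\gamma-1/6}$ for large $k$, so Lemma \ref{L:small} handles $W-W^0$.

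It remains to treat $F$. Let $\eps=\gamma/5$ and $r=\sqrt n\,k^{\gamma/2+\eps}$. Let $\tau$ be the minimum of $n$ and the exit time from $B_r$.

\begin{lemma}[The Longest Edges are Rarely Used]\label{L:top}
Almost surely, for all large $k$,
\[
E^\om\sum_{j<\tau}(|X_{j+1}-X_j|\wedge r)^2\,\mathbf1\{|X_{j+1}-X_j|>\ell\}\le nk^{4\eps}.
\]
\end{lemma}
\begin{proof}
Let $G$ be the Green function of $\om$ with pole $0$, killed outside $B_r$. The left side is at most
\[
\sum_{x\in B_r}G(x)\sum_{y:\,|y-x|>\ell}\om_{xy}(|y-x|\wedge r)^2.
\]
Without the factor $G(x)$, this is a sum of independent terms bounded by $2r^2$, with mean at most $Cr^2\log k$. By Chernoff's bound it exceeds $r^2k^\eps$ with negligible probability. Let $h=k^{\eps-\gamma}$. It suffices to show that, except with negligible probability, no open edge longer than $\ell$ has an endpoint where $G>h$.

We first claim that $r^{-2}\E|\{G>h\}|$ is negligible. The function $u=G\wedge h$ has energy at most $h$. Tile the plane by boxes of side $\rho=\lceil rk^{-A}\rceil$. Outside a negligible event, Proposition \ref{P:poin} shows that $Q\mapsto u_Q$ has nearest neighbor energy at most $Ck^{-\gamma}h$ on the lattice of boxes. It is supported on $C(r/\rho)^2$ boxes. For every $q\geq2$, Sobolev's inequality in $\Z^2$ gives
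\[
\sum_Qu_Q^q\le C_q(r/\rho)^2(k^{-\gamma}h)^{q/2}.
\]
Also $\sum_Q\sum_{x\in Q}(u(x)-u_Q)^2\le C\rho^2h$. Hence $|\{G>h\}|\le C_qr^2k^{-\eps q/2}+C\rho^2/h$. As $q$ and $A$ are arbitrary, the claim follows.

Next, opening an edge $\{x,y\}$ cannot increase $G(x)\vee G(y)$. To see this, suppose that afterwards $G(x)\ge G(y)$, so the edge carries a current $I\ge0$ from $x$ to $y$. Then opening it lowered $G(x)$ by $I(G^-(x,x)-G^-(y,x))\ge0$, where $G^-$ is the killed Green kernel without the edge.

Each edge longer than $\ell$ is closed with probability at least $1/2$. So the expected number of open ones with $G(x)\vee G(y)>h$ is at most
\[
2\sum_{|x-y|>\ell}p_{y-x}\,\mu(G(x)\vee G(y)>h)\le C\ell^{-2}\,\E|\{G>h\}|.
\]
This is negligible, since $r/\ell$ is a power of $k$.
\end{proof}

By Lemma \ref{L:top}, the quenched probability of a step longer than $r$ up to time $\tau$ is at most $nk^{4\eps}/r^2\to0$. The restriction of $F$ to edges of length at most $r$ satisfies the hypotheses of Lemma \ref{L:small}. We conclude that a.s.\ $\max_{j\le\tau}|X_j-S_j(H^t)|/b_n\to0$ in $P^\om$-probability. Since $\max_{j\le n}|S_j(H^t)|/b_n$ is tight and $r/b_n\to\infty$, we have $P^\om(\tau=n)\to1$. This proves the theorem. \qed

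\section{Bounds on the Planar Conductivity}\label{S:tech}
Here we prove Propositions \ref{P:sigma}--\ref{P:loc}. Throughout, $t$ is large and ``negligible'' refers to $t$. We use the fact that for $t'\ge t$,
\begin{equation}\label{mass}
\tfrac12\sum_{e^t<|z|\le e^{t'}}p_zz_1^2=\tfrac{\pi\beta}2(t'-t)+O(e^{-ct}).
\end{equation}
We also use the logarithmic bound on resistances in $\Z^2$. For a box $Q$ of side at most $e^{3t}$ it gives
\begin{equation}\label{osc}
\max_{x,y\in Q}(u(x)-u(y))^2\le Ct\,\cE_1(u;Q).
\end{equation}

\subsection{Upper bounds}
Let $\bar\sigma(t)\ge\sigma(t)$ be the minimum of $\|Z_1^t+\nabla^tv\|^2$ over $|v|\le e^t$. By convexity we may take the minimizer to depend only on $\om^t$. Averaging over lattice symmetries, we may also choose minimizers $v_1,v_2$ for the two coordinates such that the fields $Z_i^t+\nabla^tv_i$ are orthogonal. Let $\kappa(t)$ be the expected minimal energy in $\om$ of a function equal to $1$ at $0$ and vanishing off $B_{e^t}$.

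\begin{lemma}[Cancelling New Edges]\label{L:bump}
For $t+1\le t'\le2t$,
\[
\bar\sigma(t')\le\bar\sigma(t)+\tfrac{\pi\beta}4(t'-t)\,\kappa(t-\log t)+C.
\]
\end{lemma}
\begin{proof}
Let $m=e^t/t$. Let $\phi_x$ minimize the energy in $\om^t$ among functions equal to $1$ at $x$ and vanishing off $B_m(x)$. Call its energy $\kappa_x$. Then $0\le\phi_x\le1$ and $\E\kappa_x\le\kappa(\log m)$.

Call the edges of $\om^{t'}\setminus\om^t$ \emph{new}. A new edge is \emph{isolated} if no other new edge has an endpoint within $\ell^\infty$-distance $4m$ of one of its endpoints. Put $\zeta_x=(y-x)_1/2$ if $\{x,y\}$ is an isolated new edge, and $\zeta_x=0$ if there is no such $y$. Let $\psi=\sum_x\zeta_x\phi_x$, and let $v$ be the minimizer for $\bar\sigma(t)$. The nonzero terms of $\psi$ have disjoint supports, so $|v+\psi|\le e^{t'}$.

The $\zeta_x$ are independent of $\om^t$, and are centered by symmetry. Hence $\nabla^t\psi$ is orthogonal to $Z_1^t+\nabla^tv$. By stationarity, with energies in $\om^t$,
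\begin{equation}\label{psi}
\|\nabla^t\psi\|^2=\E[\zeta_0^2\kappa_0]+\sum_{x\ne0}\E[\zeta_0\zeta_x\,\cE(\phi_0,\phi_x)].
\end{equation}
By \eqref{mass}, the first term is at most $\frac{\pi\beta}4(t'-t)\kappa(\log m)+C$. In the sum, only $x\notin B_{4m}$ with $|x|\le2e^t$ contribute. For these, $\E|\zeta_0\zeta_x|\le Ce^{-2t}$. Also $|\cE(\phi_0,\phi_x)|$ is at most the number of edges joining the two supports, whose mean is at most $Cm^4|x|^{-4}$. So the sum is $O(m^2e^{-2t})$.

On an isolated new edge, $Z_1+\nabla(v+\psi)=\nabla v$ is at most $2e^t$. These edges contribute $O(1)$. A new edge $\{x,y\}$ fails to be isolated with conditional probability $O(m^2e^{-2t})$. In that case $\psi$ vanishes at $x$ and $y$, and the field is at most $3|y-x|$. These edges contribute $O((t'-t)/t^2)$.
\end{proof}

\begin{lemma}[Annuli in Series]\label{L:ann}
There is $j_0$ such that for integers $J>j_0$,
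\[
\frac1{\kappa(J)}\ge\sum_{j_0\le j<J}\frac1{2\pi(1+C/j)\,\bar\sigma(j-3\log j)+C\log j}.
\]
\end{lemma}
\begin{proof}
Let $\ell_j=e^jj^{-3}$ and $\Psi(x)=x+(v_1(x),v_2(x))$, with the minimizers for $\bar\sigma(\log\ell_j)$. Let $u_j=f_j(\log|\Psi|)$. Here $f_j$ equals $1$ up to $j+1/j$, equals $0$ from $j+1-1/j$ on, and is linear in between. Then $u_j(x)=1$ for $\log|x|\le j+\frac1{2j}$, and $u_j(x)=0$ for $\log|x|\ge j+1-\frac1{2j}$.

An edge $\{x,y\}$ of length at most $\ell_j$ with $\nabla u_j\ne0$ lies in the annulus $e^j\le|x|\le e^{j+1}$. On it,
\[
|\nabla u_j|\le(1+C/j)\big(|x\cdot\nabla\Psi|\,|x|^{-2}+C\ell_je^{-2j}|\nabla\Psi|\big).
\]
By stationarity and orthogonality, these edges have expected energy at most $2\pi(1+C/j)\bar\sigma(\log\ell_j)$. On longer edges $|\nabla u_j|\le C(1\wedge e^{-j}|x-y|)$, and their expected energy is at most $C\log j$.

For $i<j$, an edge on which $\nabla u_i$ and $\nabla u_j$ are both nonzero is longer than $\ell_j$. It joins $B_{e^{i+1}}$ to $\{|x|>e^j\}$. So $\E|\cE(u_i,u_j)|$ is at most $C\log j$ if $j=i+1$, and at most $Ce^{2(i-j)}$ otherwise. Therefore
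\[
\E\,\cE\Big(\sum a_ju_j\Big)\le\sum a_j^2\big(2\pi(1+C/j)\bar\sigma(\log\ell_j)+C\log j\big).
\]
Minimize subject to $\sum a_j=1$.
\end{proof}

\begin{corollary}\label{C:up}
For $t\ge1$ we have $\bar\sigma(t)\le Ct^\gamma$ and $\kappa(t)\le Ct^{\gamma-1}$.
\end{corollary}
\begin{proof}
Let $\eps=\min(\gamma,1-\gamma)/10$ and $S(t)=Mt^\gamma(1-t^{-\eps})$, with $M\ge1$. Suppose that $\bar\sigma\le S$ on $[2,t]$. For $t$ above a threshold independent of $M$, Lemma \ref{L:ann} gives
\[
\frac1{\kappa(t-\log t)}\ge\frac1{2\pi M}\sum_{j_0\le j<t-\log t-1}j^{-\gamma}(1+j^{-\eps}-Cj^{-\gamma/2})\ge\frac{t^{1-\gamma}(1+t^{-\eps})}{2\pi M(1-\gamma)}.
\]
The last step uses $1/(1-\gamma-\eps)>1/(1-\gamma)$ to absorb the lower order terms. Let $\Delta=t^{1-\gamma/2}$. Since $\pi^2\beta(1-\gamma)/2=\gamma$, Lemma \ref{L:bump} yields
\[
\bar\sigma(t+\Delta)\le S(t)+\gamma Mt^{\gamma-1}\Delta\,(1+t^{-\eps})^{-1}+C.
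\]
On the other hand,
\[
S(t+\Delta)=S(t)+\gamma Mt^{\gamma-1}\Delta\big(1-(1-\eps/\gamma)t^{-\eps}+O(t^{-\gamma/2})\big).
\]
The second expression exceeds the first for large $t$, uniformly in $M\ge1$. Choose $M$ so that $\bar\sigma\le S$ on a long enough initial interval. By induction $\bar\sigma\le S$ on $[2,\infty)$, and the bound on $\kappa$ follows from the first display.
\end{proof}

\subsection{Homogenization at bounded range}
We first describe a way of making correctors local. Let $Q$ be a box of side $L\ge10e^t$, and let $h\le\infty$. Let $v_Q$ minimize the energy of $Z_1^t+\nabla^tv$ inside $Q$, among functions with $|v|\le h$ that vanish within distance $2e^t$ of $Q^c$. Put $v^{L,h}=L^{-2}\sum_Qv_Q$, the sum being over all boxes of side $L$. This function is stationary, and is an average of $L^2$ tilings. It is bounded by $h$, and $|v^{L,\infty}|\le L$ by the maximum principle. By convexity, and by comparison of $v_Q$ with $0$, the field $W=Z_1^t+\nabla^tv^{L,h}$ satisfies
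\begin{equation}\label{tile}
\|W\|^2\le L^{-2}\,\E[\text{minimal energy in }Q]+Ce^t/L,\qquad \sum_{B_L}\Gamma W\le C\sum_{B_{3L}}\Gamma Z^t.
\end{equation}

For a vector field $g$ on $\R^2$, let $\mathrm d_g(x)$ be the integral of $\dv g$ over the unit square centered at $x\in\Z^2$.

\begin{lemma}\label{L:hom}
Let $\ell=e^t$, and let $L$ be an integer with $t^{2/3}/2\le\log(L/\ell)\le2t^{2/3}$.
\begin{enumerate}
\item[(i)] The difference $\|Z_1^t+\nabla^tv^{L,\infty}\|^2-\sigma(t)$ is negligible.
\item[(ii)] Fix $A$. Let $g$ be smooth and supported in $[-L/10,L/10]^2$, with $|\partial^ig|\le t^AL^{-1-i}$ for $i\le2$. There are random flows $J,J'$ on the edges of $\om^t$ in $B_{L/4}$ such that $\dv(J+J')=\mathrm d_g$. The flow $J$ lives on edges that touch the support of $g$, and for a negligible $\delta$,
\[
\tfrac12\E\,\Gamma J(x)\le|g(x)|^2/\sigma(t)+\delta L^{-2},\qquad \E\,\cE(J')\le\delta.
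\]
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1: the torus.} Sample the model of range $\ell$ on the torus of side $L$, agreeing with $\om^t$ inside $B_{L/3}$, and lift it periodically. In Steps 1--4, $\om$ and $Z$ refer to this graph. Let $\Phi(x)=x+\chi(x)$ be harmonic, with $\chi$ periodic and of average zero. By symmetry and harmonicity, there is $s_L\in[1,Ct]$ such that
\[
\tfrac12\E\sum_y\nabla\Phi_{i,0y}\nabla\Phi_{j,0y}=\tfrac12\E\sum_yZ_{j,0y}\nabla\Phi_{i,0y}=s_L\delta_{ij}.
\]
By Bernstein's inequality, outside an event of probability $e^{-ct^3}$, every box $Q$ of side $\lceil t\ell\rceil$ satisfies $\sum_Q\Gamma Z\le Ct|Q|$. All random quantities below are bounded by powers of $L$, so we may ignore the exceptional event. By \eqref{osc}, these boxes satisfy
\begin{equation}\label{weight}
\sum_Qu^2\,\Gamma Z\le Ct\sum_Qu^2+Ct^4\ell^2\cE_1(u;Q).
\end{equation}

\emph{Step 2: hole filling.} Fix $x_0$ and $r\ge t^2\ell$, and put $E(r)=\cE(\Phi;B_r(x_0))$. Let $\eta$ be a $C/r$-Lipschitz cutoff, equal to $1$ on $B_{2r}(x_0)$ and to $0$ off $B_{3r}(x_0)$. Let $c$ be the average of $\Phi$ on $B_{4r}(x_0)\setminus B_r(x_0)$. Testing harmonicity against $\eta(\Phi-c)$ gives
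\[
E(r)\le C\,(E(4r)-E(r))^{1/2}\Big(r^{-2}\sum|\Phi-c|^2\,\Gamma Z\Big)^{1/2}.
\]
The sum is over sites within distance $\ell$ of $B_{3r}(x_0)\setminus B_{2r}(x_0)$. By \eqref{weight} and the Poincar\'e inequality in the annulus, the right side is at most $C\sqrt t\,(E(4r)-E(r))$. Hence $E(r)\le(1-c/\sqrt t)E(4r)$. Iterating from $t^2\ell$ to $L$, and using $E(L)\le CtL^2$, we get
\begin{equation}\label{holder}
\max_e|\nabla_e\Phi|^2\le L^2e^{-ct^{1/6}},
\end{equation}
where the maximum is over open edges.

\emph{Step 3: concentration.} For a deterministic antisymmetric $\alpha$ on the torus, let $Y=\sum_e\om_e\alpha_e\nabla_e\Phi_i$. Use superscripts $\pm$ for the configurations in which a given edge $e$ is open or closed. Let $\Pi$ be the projection onto divergence free flows of $\om^+$. Then $\nabla\Phi^+=\Pi\nabla\Phi^-$, and the part of $\nabla\Phi^-$ off $e$ is already divergence free. Hence
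\[
Y^+-Y^-=(\Pi\alpha)_e\,\nabla_e\Phi_i^-,\qquad \nabla_e\Phi_i^-=(1+R_e^-)\nabla_e\Phi_i^+.
\]
Here $R_e^-\le Ct$ is the resistance between the endpoints of $e$ in $\om^-$. The Efron--Stein inequality now gives
\[
\Var Y\le Ct^2\,\E\Big[\max_e|\nabla_e\Phi|^2\sum_e\om_e\alpha_e^2\Big].
\]

We use this twice, together with \eqref{holder}. First, let $\alpha$ be a nearest neighbor flow of energy $Ct$ from the uniform distribution to $0$. Then $Y-\chi_i(0)$ is deterministic and $\E\chi(0)=0$. So $L^{-2}\E|\chi(0)|^2$ is negligible. By \eqref{weight},
\begin{equation}\label{chi}
L^{-2}\,\E\big[|\chi(0)|^2\,\Gamma Z(0)\big]\ \text{ is negligible.}
\end{equation}
Second, fix $A'$ and let $Q$ be a box of side $\rho=\lceil Lt^{-A'}\rceil$. Then
\begin{equation}\label{flux}
\frac1{2|Q|}\sum_{x\in Q}\sum_yZ_{j,xy}\nabla\Phi_{i,xy}-s_L\delta_{ij}\ \text{ has negligible second moment.}
\end{equation}

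\emph{Step 4: flows.} Let $J_{xy}=(g(x)+g(y))\cdot\nabla\Phi_{xy}/(2s_L)$. It satisfies the bound in (ii), with $s_L$ in place of $\sigma(t)$. By harmonicity,
\[
\dv J(x)=\frac1{2s_L}\sum_y(g(y)-g(x))\cdot\nabla\Phi_{xy}.
\]
Let $f=\mathrm d_g-\dv J$. It has total sum zero and is supported in $B_{L/8}$. Cover its support by disjoint boxes $Q$ of side $\rho$, forming a box inside $B_{L/4}$. By Step 1 and Cauchy--Schwarz, the second moment of $\sum_{x\in Q}\sum_y|Z_{xy}||\nabla\Phi_{xy}|$ is at most $Ct^2\rho^4$. Use this, freeze the derivative of $g$ on $Q$, and apply \eqref{flux}. We obtain
\[
\E\Big(\sum_Q|f|\Big)^2\le Ct^{2A+2}(\rho/L)^4,\qquad \E\Big(\sum_Qf\Big)^2\le Ct^{2A+2}(\rho/L)^6.
\]
Given $u$, split it on each $Q$ as $(u-u_Q)+u_Q$. By \eqref{osc} and the Poincar\'e inequality,
\[
\Big(\sum_xfu\Big)^2\le C\,\cE_1(u;B_{L/4})\sum_{Q}\Big[t\Big(\sum_{x\in Q}|f|\Big)^2+\frac{L^2}{\rho^2}\Big(\sum_{x\in Q}f\Big)^2\Big].
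\]
By duality, the nearest neighbor flow $J'$ of least energy in $B_{L/4}$ with divergence $f$ has $\E\,\cE(J')\le Ct^{2A+3-2A'}$. Since $A'$ is arbitrary, this is negligible.

\emph{Step 5: comparison of $s_L$ and $\sigma(t)$.} Take $g=L^{-1}\phi(\cdot/L)\e_1$ for a fixed bump $\phi\ge0$. Let $u(x)=x_1+v(x)$, where $v$ is any bounded function of the original configuration. Take expectations in the identity $-\sum u\,\mathrm d_g=\sum_e(J+J')_e\nabla_eu$. By stationarity, the left side has mean $(1+O(1/L))\sum_xg_1(x)$, and $\sum_xg_1(x)\asymp L$. By Cauchy--Schwarz, the right side has mean at most
\[
\|Z_1^t+\nabla^tv\|\Big(s_L^{-1/2}\sum_xg_1(x)+CL\,(\E\,\cE(J'))^{1/2}\Big).
\]
Hence $s_L\le\sigma(t)$ up to a negligible error.

Conversely, identify the torus with a box $Q$. Use $\eta\chi_1$ as a competitor for $v_Q$, where $\eta$ cuts off over a boundary layer of width $\rho$. With bars denoting averages over the two ends of an edge,
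\begin{equation}\label{cut}
Z_1+\nabla(\eta\chi_1)=(1-\bar\eta)Z_1+\bar\eta\,\nabla\Phi_1+\bar\chi_1\nabla\eta.
\end{equation}
The first two terms together have expected energy at most $L^2(s_L+Ct\rho/L)$. By \eqref{chi}, the last has expected energy a negligible multiple of $L^2$. As $A'$ is arbitrary, \eqref{tile} gives $\sigma(t)\le\|Z_1^t+\nabla^tv^{L,\infty}\|^2\le s_L$ up to a negligible error. This proves (i), and allows us to replace $s_L$ by $\sigma(t)$ in (ii). Finally, replace $J,J'$ by their conditional expectations given $\om^t$.
\end{proof}

\subsection{Lower bounds}
Let $R^t(z)$ be the minimal energy of a unit flow in $\om^t$ between $0$ and $z$. Define
\[
\cR(t)=\int_0^t\frac{du}{2\pi\sigma(u)}.
\]
By Corollary \ref{C:up}, $\cR(t)\ge ct^{1-\gamma}$.

\begin{lemma}[Currents through New Edges]\label{L:low}
With $c_z=(1+\E R^t(z))^{-1}$,
\[
\sigma(t+1)\ge\sigma(t)+\tfrac12\sum_{e^t<|z|\le e^{t+1}}p_zc_zz_1^2.
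\]
\end{lemma}
\begin{proof}
For a pair $e=(x,y)$ with length in $(e^t,e^{t+1}]$, let $\theta_e$ be the optimal unit flow from $y$ to $x$ in $\om^t$. Put
\[
J=H_1^t+\sum_ec_{y-x}(y-x)_1\big[\om_e\mathbf1_e+(\om_e-p_e)\theta_e\big].
\]
Given $\om^t$, the terms $(\om_e-p_e)\theta_e$ are independent and centered, so the series converges. Its divergence at any site is $\sum_zp_zc_zz_1=0$. Let $\Sigma$ denote the last term in the statement. Then $\langle J,Z_1^{t+1}\rangle=\sigma(t)+\Sigma$ and $\|J\|^2\le\sigma(t)+\Sigma$. Since $J$ is orthogonal to gradients, $\sigma(t+1)\ge2\langle J,Z_1^{t+1}\rangle-\|J\|^2$.
\end{proof}

\begin{lemma}[Resistances]\label{L:res}
For $e^t<|z|\le e^{t+1}$ we have $1+\E R^t(z)\le2\cR(t)(1+Ct^{-c})$.
\end{lemma}
\begin{proof}
Let $\psi_j$ be a smooth step rising from $0$ to $1$ on $[j,j+j^{-2}]$, and let
\[
g_j(x)=\frac{x}{2\pi|x|^2}\,(\psi_j-\psi_{j+1})(\log|x|).
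\]
For $j_0\le j\le t-4$, apply Lemma \ref{L:hom}(ii) to $g_j$, with $L=\lceil100e^j\rceil$ and with $t_j=j-j^{2/3}$ in place of $t$. Call the resulting flows $J_j,J_j'$.

We have $\E\,\cE(J_j)\le(2\pi\sigma(t_j))^{-1}+Cj^{-2}$. Only consecutive $J_j$ overlap, and on the overlap each has expected energy $O(j^{-2})$. By Minkowski's inequality, $\sum_jJ_j'$ has bounded expected energy. The sum $\sum_j(J_j+J_j')$ is a unit flow from a shell of bounded radius to a rotationally spread shell of radius comparable to $e^t$.

Make the same construction around $z$, reversed. The two main parts $\sum J_j$ have disjoint supports. Deterministic nearest neighbor flows of bounded energy join $0$ and $z$ to their inner shells, and join the outer shells to each other. Thus
\[
(\E R^t(z))^{1/2}\le\Big(2\sum_j\frac1{2\pi\sigma(t_j)}\Big)^{1/2}+C.
\]
By monotonicity and a change of variables, the sum over $j$ is at most
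\[
C+\cR(t)+C\int_1^t\frac{u^{-1/3}}{\sigma(u)}\,du.
\]
Split this integral at $t^{(1-\gamma)/2}$, and use $\sigma\ge1$ and $\cR(t)\ge ct^{1-\gamma}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:sigma}]
By Lemmas \ref{L:low} and \ref{L:res}, together with \eqref{mass} and monotonicity,
\[
\sigma(t+1)-\sigma(t)\ge\frac{\pi\beta(1-Ct^{-c})}{4\cR(t)},\qquad \cR(t+1)-\cR(t)\le\frac1{2\pi\sigma(t)},\qquad \sigma(t)\cR(t)\ge\frac t{2\pi}.
\]
Let $I(t)=(1-\gamma)\log\sigma(t)-\gamma\log\cR(t)$. Since $(1-\gamma)\pi\beta/4=\gamma/(2\pi)$, these bounds give $I(t+1)-I(t)\ge-Ct^{-1-c}$. By Corollary \ref{C:up}, $I$ is bounded above. So $I$ has a finite limit along the integers. The same limit holds along the reals, because $\sigma$ is monotone and $\cR(t+1)/\cR(t)\to1$.

Consequently $\cR^{\gamma/(1-\gamma)}\cR'$ tends to a positive constant. Integrating gives $\cR(t)\sim ct^{1-\gamma}$, and hence $\sigma(t)\sim\sigma_*t^\gamma$.
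\end{proof}

\subsection{The remaining propositions}
\begin{proof}[Proof of Proposition \ref{P:poin}]
By Cauchy--Schwarz, it suffices to construct a flow in $5Q$ with divergence $\rho^{-2}(\mathbf1_Q-\mathbf1_{Q'})$ and energy at most $C(\log\rho)^{-\gamma}$. Say $Q'=Q+\rho\e_1$. This divergence is $\mathrm d_{f\e_1}$, where $f$ is a tent of height $1/\rho$ in $x_1$ times the indicator of an interval in $x_2$.

Let $L=\lceil\sqrt\rho\rceil$, and define $t$ by $t+t^{2/3}=\log L$. Take a smooth partition of unity $(\phi_i)$, made of translates of one bump of radius $L/10$ centered at lattice points $x_i$. The difference $f-\sum f(x_i)\phi_i$ is $O(L\rho^{-2})$, except within distance $L$ of two segments of length $2\rho$, where it is $O(1/\rho)$. It is therefore carried by a nearest neighbor flow of energy $O(L/\rho)$.

Let $\theta_i$ be the flow of least energy on the edges of $\om^t$ in $B_{L/4}(x_i)$ with divergence $\mathrm d_{\phi_i\e_1/L}$. Its energy is always bounded, since nearest neighbor edges are available. Its expected energy is at most $C(\log\rho)^{-\gamma}$, by Lemma \ref{L:hom}(ii) and Proposition \ref{P:sigma}. The flow $\sum_iLf(x_i)\theta_i$ has energy at most $C\rho^{-1}\sum_i\cE(\theta_i)$. This sum has $O(\rho)$ terms, which split into a bounded number of independent families. By Hoeffding's inequality, the energy exceeds $C(\log\rho)^{-\gamma}$ with probability at most $Ce^{-c\rho/\log^2\rho}$.
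\end{proof}

\begin{proof}[Proof of Proposition \ref{P:loc}]
We treat the first coordinate. Let $v^0=v^{L,\infty}$ at range $e^t$, with $L=\lfloor\ell/10\rfloor$. Then $\|W^0-H_1^t\|^2=\|W^0\|^2-\sigma(t)$ is negligible by Lemma \ref{L:hom}(i). Let $\Psi(x)=x_1+v^0(x)$. Define $\phi_x$, $\kappa_x$ and isolated new edges as in Lemma \ref{L:bump}, but with $m=e^{t/4}$. We claim that
\begin{equation}\label{med}
\E\big[\kappa_0(\Psi(z)-\Psi(0))^2\big]\le Ct^{\gamma-1}|z|^2\qquad\text{for }e^t<|z|\le\ell.
\end{equation}

Tile the plane by boxes of side $\rho=\lceil e^{3t/4}\rceil$, and let $\bar\kappa$ be the average of $\kappa_x$ over one of them, $Q$. Opening an edge changes $O(m^2)$ of the $\kappa_x$, each by at most one. So $\Var\bar\kappa\le Cm^4\rho^{-2}$ by Efron--Stein. Let $\mathcal A$ be the event that $\bar\kappa\le Ct^{\gamma-1}$ and that Proposition \ref{P:poin} holds for all adjacent boxes within distance $3\ell$ of $Q$. By Corollary \ref{C:up} and Chebyshev's inequality, $\mu(\mathcal A^c)\le e^{-t/3}$.

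By stationarity, the left side of \eqref{med} is at most
\[
\E\Big[\bar\kappa\max_{x\in Q}(\Psi(x+z)-\Psi(x))^2\Big].
\]
The event $\mathcal A^c$ contributes at most $C\ell^2e^{-t/6}\le|z|^2/t$. On $\mathcal A$, join $x$ to $x+z$ by a chain of $O(|z|/\rho)$ boxes. The expected energy of $\Psi$ in $\om^t$, on five times any of these boxes, is at most $C\rho^2t^\gamma$. Use Proposition \ref{P:poin} along the chain and \eqref{osc} at its two ends. The maximum then has expectation at most $C|z|^2+C\rho^2t^{1+\gamma}\le C|z|^2$ on $\mathcal A$. This proves \eqref{med}.

Now put $\zeta_x=(\Psi(y)-\Psi(x))/2$ for isolated new edges $\{x,y\}$, and $\psi=\sum\zeta_x\phi_x$. Then $|v^0+\psi|\le\ell$, and $Z_1+\nabla(v^0+\psi)$ vanishes on isolated new edges. Given $\om^t$, two sites at distance at most $2e^t$ are both endpoints of new edges with probability $O(e^{-4t})$. So the off-diagonal terms in \eqref{psi} contribute $O(\ell^2m^2e^{-4t})=O(e^{-t})$. The new edges that are not isolated contribute the same amount. By \eqref{med} and \eqref{mass}, the diagonal term is at most $Ct^{\gamma-1/3}$. The triangle inequality gives
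\[
\bar\sigma(t')\le\sigma(t)+Ct^{\gamma-1/6}.
\]

Let $v=v^{L',\ell}$ at range $e^{t'}$, with $L'=\lceil\ell t^4\rceil$. As a competitor, take the minimizer for $\bar\sigma(t')$ cut off over a layer of width $\ell t^2$. As in \eqref{cut}, this gives $\|W\|^2\le\bar\sigma(t')+C/t$. Since $\langle W,H_1^t\rangle=\sigma(t)$, we obtain
\[
\|W-H_1^t\|^2=\|W\|^2-\sigma(t)\le Ct^{\gamma-1/6}.
\]

Finally, let $g$ be $\Gamma(\e\cdot W^0)$ or $\Gamma(W-W^0)$, with both coordinates included. It is nonnegative and is determined by the edges within distance $CL'$. By stationarity and \eqref{tile},
\[
N(g)^2\le\frac C{L'^2}\,\E\Big(\sum_{B_{CL'}}g\Big)^2\le\frac C{L'^2}\,\E\Big(\sum_{B_{C'L'}}\Gamma Z^{t'}\Big)^2\le CL'^2t^2.\qedhere
\]
\end{proof}

\end{document}
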